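\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,tikz-cd,hyperref}
\usepackage[capitalise]{cleveref}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\tqed}{\hfill$\triangleleft$}

\begin{document}

\title{Mahowald invariants of Burnside rings exhaust the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A virtual finite $G$-set determines a class in the stable cohomotopy of $BG$, whose leading term in the skeletal filtration is its Mahowald invariant. For cyclic $p$-groups these invariants were computed by Balderrama, Hou, and Zhang, and have chromatic height one. We prove that every nonzero element of the positive stable stems arises in this way from some finite group. The proof rests on a Kan--Thurston theorem for locally finite groups, which extends the Barratt--Priddy--Quillen theorem to every connective cover of $QS^0$. For $G=C_p^n$ with $p$ odd, we relate the Mahowald invariants of the Burnside ring to the $n$th Greek letter family. As a consequence, the degrees of stable $C_3\times C_3$-maps between representation spheres are not determined by the congruences coming from cyclic quotients.
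\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mahowald invariants of finite $G$-sets}

A finite set with an action of a finite group $G$ determines a covering space of $BG$, and so by transfer a stable map $\Sigma^\infty_+BG\to S$. This defines a homomorphism $A(G)\to\pi^0(BG)$ out of the Burnside ring. Filtering $BG$ by its skeleta then connects $A(G)$, a free abelian group with an elementary description, to the stable homotopy groups of spheres.

\begin{defn}\label{def:mi}
Following \cite[\S2.3]{BHZ}, let $m_k(G)\subset A(G)$ be the ideal of those $X$ that vanish in the stable cohomotopy of the $(k-1)$-skeleton of $BG$. Equivalently, $X\colon\Sigma^\infty_+BG\to S$ lifts to $\tau_{\geq k}S$. Each such lift determines a class in $H^k(G;\pi_kS)$, which we call a \emph{leading term} of $X$.

If $X\in m_k(G)\setminus m_{k+1}(G)$, then the \emph{Mahowald invariant}
\[
M_G(X)\subset H^k(G;\pi_kS)
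\]
is the set of its leading terms, and we write $|M_G(X)|=k$. Its \emph{values} are the elements $\langle y,z\rangle\in\pi_kS$ for $y\in M_G(X)$ and $z\in H_k(G;\bbZ)$.\tqed
\end{defn}

This is a form of the generalized root invariant of Greenlees and May \cite{GM95}. For $G=C_p$ it encodes the classical Mahowald invariants of the powers of $p$, which Mahowald and Ravenel identified with the $\alpha$ family at odd primes \cite{MR93}. For $G=C_{p^n}$ it is the $E_2$-page form of the invariant $M_{C_{p^n}}(X^{C_p})$ of Balderrama, Hou, and Zhang \cite{BHZ}, who computed it for every $X$. At odd primes they obtain, modulo indeterminacy, the elements of order at most $p^n$ in the image of $J$.

Their method is a reduction to $K$-theory through the Adams conjecture, and it sees only the marks of $X$ at cyclic subgroups. They expect the rest of the Burnside ring to be hard, and to involve higher chromatic heights. This raises the following question.

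\begin{question}
Which elements of $\pi_\ast S$ are Mahowald invariants of finite $G$-sets?\tqed
\end{question}

Our main theorem is that all of them are. In fact a single $G$-set accounts for an entire stem, with no indeterminacy.

\begin{theorem}[{\ref{thm:universal}}]\label{thm:A}
Fix $k\geq1$ and a nonzero subgroup $\Theta\subset\pi_kS$. There exist a finite group $G$, a finite $G$-set $X$, and a homomorphism $z\colon\Theta\to H_k(G;\bbZ)$ for which $|M_G(X-|X|)|=k$ and
\[
\langle y,z(\theta)\rangle=\theta\qquad\text{for all }y\in M_G(X-|X|)\text{ and }\theta\in\Theta.
\]
If $\Theta$ is a $p$-group, then $G$ may be taken to be a $p$-group.\tqed
\end{theorem}

Thus every stable stem can be found inside the torsion-free ring $\pi_0S_G$, and no proper approximation to the sphere can play the role for all finite groups that $J$-theory plays for cyclic groups.

\begin{cor}[{\ref{cor:universal}}]\label{cor:A}
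Fix $k\geq1$.
\begin{enumerate}
\item For some finite group $G$, the group $\pi_kS$ is a quotient of $m_k(G)/m_{k+1}(G)$.
\item If a map of spectra $S\to R$ is not injective on $\pi_k$, then for some finite group $G$ there is an element of $A(G)\setminus m_{k+1}(G)$ that vanishes in the $R$-cohomology of the $k$-skeleton of $BG$.\tqed
\end{enumerate}
\end{cor}

\subsection{Locally finite groups and the Whitehead tower of $QS^0$}

Kan and Thurston \cite{KT76} proved that every connected space receives an acyclic map from the classifying space of a discrete group. The groups built in their theorem and its refinements \cite{BDH80} are assembled from infinite acyclic groups by amalgamation. To reach the Burnside ring we need unions of \emph{finite} groups. No such theorem can hold in general: by Miller's theorem \cite{Mil84}, every map from the classifying space of a finite group to a connected finite complex is null. We show that it does hold for spaces with finitely many nonzero homotopy groups.

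\begin{theorem}[{\ref{thm:kt}}]\label{thm:B}
Let $Y$ be a connected space with finitely many nonzero homotopy groups. There exists an acyclic map $BL\to Y$ with $L$ a countable locally finite group if and only if all homotopy groups of $Y$ are countable and locally finite. In particular, every connected $\pi$-finite space is a plus construction of $BL$ for some locally finite group $L$.\tqed
\end{theorem}

The Barratt--Priddy--Quillen theorem \cite{BP72} identifies $Q_0S^0$ with $B\Sigma_\infty^+$. \cref{thm:B} extends this to the whole Whitehead tower.

\begin{theorem}[{\ref{thm:tower}}]\label{thm:C}
There is a tower of countable locally finite groups
\[
\cdots\to L_3\to L_2\to L_1=\Sigma_\infty
\]
with compatible equivalences $BL_k^+\simeq\Omega^\infty\tau_{\geq k}S$. In particular $H_i(L_k;\bbZ)=0$ for $0<i<k$, and $H_k(L_k;\bbZ)\cong\pi_kS$.\tqed
\end{theorem}

\begin{ex}
One may take $L_2$ to be the infinite alternating group and $L_3$ to be Schur's double cover of it. This is the familiar link between the first two stems and the sign and spin representations of the symmetric groups. The third stem has previously been approached by passing to categorical groups \cite{EG17}. By \cref{thm:C}, ordinary finite groups suffice in every degree.\tqed
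\end{ex}

\subsection{Elementary abelian groups and geometric fixed points}\label{ssec:introelem}

The groups produced by \cref{thm:A} are not explicit. To see higher heights in a specific group, let $p$ be odd and $G=C_p^n$. For $t\geq1$, let $X_t\in A(G)$ be the element with mark $p^t$ at $G$ and mark $0$ at every proper subgroup. Its Mahowald invariants grow at the rate of $v_n$-periodicity.

\begin{theorem}[{\ref{thm:slope}}]\label{thm:D}
We have $|M_G(X_t)|=2(p^n-1)t+O(1)$ as $t\to\infty$.\tqed
\end{theorem}

The exact answer is tied to the problem, posed in \cite[Question 1.1.1]{BHZ}, of finding the image of a geometric fixed point map. Let $\lambda$ be a sum of $(p^n-1)/(p-1)$ nontrivial complex characters of $G$ with distinct kernels, and set
\[
V_t=((p-1)t-1)\lambda.
\]
The theorem of Iriye \cite{Iri89}, applied to any quotient of $G$ of order $p$, shows that
\begin{equation}\label{eq:iriye}
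\operatorname{Im}\left(\Phi^G\colon\pi_{V_t}S_G\to\bbZ\right)\subset p^t\bbZ,
\end{equation}
with equality when $n=1$. Write $\alpha_t^{(n)}$ for the $n$th Greek letter element on the $n$-line of the Adams--Novikov $E_2$-page \cite{MRW77}. It lies in stem $d=2\dim_{\mathbb C}V_t+n$.

\begin{theorem}[{\ref{thm:greek}}]\label{thm:E}
If equality holds in \eqref{eq:iriye}, then $\alpha_t^{(n)}$ is a permanent cycle. Moreover $X_t\in m_d(G)$, and a leading term of $X_t$ evaluates on a product of lens spaces to a class represented by $\pm\alpha_t^{(n)}$.\tqed
\end{theorem}

\begin{theorem}[{\ref{thm:ranktwo}}]\label{thm:F}
Let $n=2$. There is an integer $k\geq 1$ for which equality holds in \eqref{eq:iriye} whenever $k\mid t$. Whenever equality holds, $|M_G(X_t)|=d$ and $M_G(X_t)$ has a value detected by $\beta_t$.\tqed
\end{theorem}

\begin{ex}
At the prime $3$, Shimomura showed that $\beta_t$ is not a permanent cycle for $t\equiv4,7,8\pmod9$; see \cite{Shi97} and the introduction to \cite{BP04}. So for $G=C_3\times C_3$, the inclusion \eqref{eq:iriye} is an equality for infinitely many $t$ and is strict for infinitely many $t$. For instance, no stable $G$-map $S^{7\lambda}\to S^0$ has degree $81$ on fixed points, although every cyclic quotient of $G$ permits this degree. The obstruction is the Adams--Novikov differential on $\beta_4$, in stem $58$.\tqed
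\end{ex}

\begin{rmk}
\cref{thm:A,thm:B,thm:C} hold at all primes, but give no bounds on the orders of the groups involved. We do not prove equality in \eqref{eq:iriye} for any $t$ when $n\geq3$, so \cref{thm:E} is conditional there. The lower bound in \cref{thm:D} and the first part of \cref{thm:F} use the equivariant periodicity theorem of Burklund, Hausmann, Levy, and Meier \cite{BHLM}.\tqed
\end{rmk}

\subsection{Notation}
\begin{itemize}
\item $S$ and $S_G$ are the nonequivariant and $G$-equivariant sphere spectra, and $A(G)=\pi_0S_G$.
\item $\Phi^H$ denotes $H$-geometric fixed points, and $a_V\colon S^0\to S^V$ is the Euler class of a representation $V$.
\item $BG^V$ is the Thom spectrum of $V$ over $BG$.
\item A group is \emph{locally finite} if its finitely generated subgroups are finite.
\item A map is \emph{acyclic} if its homotopy fibers have the integral homology of a point. Such maps are homology isomorphisms, and are closed under composition and pullback.
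\item Fibers, pushouts, and colimits of spaces are homotopical.
\end{itemize}

\section{A Kan--Thurston theorem for locally finite groups}\label{sec:kt}

In this section we prove \cref{thm:B}. We map a finite group to $Y$ and enlarge it repeatedly, killing the homology of the fiber one class at a time. The fiber has fewer nonzero homotopy groups than $Y$, so by induction each class is carried by a finite group. We kill the class by an amalgamation, and then return to finite groups by passing to a quotient. The necessary group theory is in \cref{ssec:groups}, and the induction is in \cref{ssec:killing}.

\subsection{Acyclic groups and virtually free groups}\label{ssec:groups}

The first lemma is standard; the construction goes back to Hall \cite{Hal59}.

\begin{lemma}\label{lem:acyclic}
Every finite group $H$ is a subgroup of a locally finite group $C$ with $\widetilde H_\ast(C;\bbZ)=0$.
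\end{lemma}
\begin{proof}
Set $H_0=H$. Let $H_{i+1}$ be the symmetric group on the set $H_i\times H_i$, and embed $H_i$ by letting $h$ act as left translation by $(h,1)$. Translation by $(1,h)$ and by $(h,h)$ define two further free actions of $H_i$ on this set, and all three actions are isomorphic. So there are $s,d\in H_{i+1}$ such that $sH_is^{-1}$ commutes with $H_i$ and $dhd^{-1}=h\cdot shs^{-1}$ for all $h\in H_i$. This says that $C=\bigcup H_i$ is mitotic, and mitotic groups are acyclic \cite[Theorem 4.2]{BDH80}.
\end{proof}

\begin{defn}
A \emph{torsion $j$-type} is a connected space whose homotopy groups are countable and locally finite, and vanish above degree $j$.\tqed
\end{defn}

The next lemma expresses the goodness of virtually free groups, in the sense of Serre \cite[I.2.6]{Ser97}.

\begin{lemma}\label{lem:factor}
Let $\Gamma$ be a finitely generated virtually free group and $Y$ a torsion $j$-type. Every map $B\Gamma\to Y$ factors up to homotopy through $B(\Gamma/N)$ for some free normal subgroup $N\subset\Gamma$ of finite index.
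\end{lemma}
\begin{proof}
Let $N$ range over the free normal subgroups of finite index. These are finitely generated, and are cofinal among all subgroups of finite index. We claim that if $M$ is a torsion abelian group on which $\Gamma$ acts through a finite quotient, then
\begin{equation}\label{eq:good}
\colim_NH^\ast(\Gamma/N;M)\cong H^\ast(\Gamma;M).
\end{equation}
We may restrict to those $N$ that act trivially on $M$. As $N$ is free, $H^q(N;M)=0$ for $q\geq2$. Any homomorphism $N\to M$ has finite image, so $\colim_NH^1(N;M)=0$. The colimit of the Hochschild--Serre spectral sequences now gives \eqref{eq:good}.

We factor $B\Gamma\to\tau_{\leq i}Y$ by induction on $i$. For $i=1$, a factorization exists because the image of $\Gamma$ in $\pi_1Y$ is finite. For $i\geq 2$, suppose we have chosen a factorization of $B\Gamma\to\tau_{\leq i-1}Y$ through $B(\Gamma/N)$. The obstruction to lifting $B(\Gamma/N)$ to $\tau_{\leq i}Y$ lies in $H^{i+1}(\Gamma/N;\pi_iY)$ and vanishes on $\Gamma$. By \eqref{eq:good}, a lift exists after shrinking $N$. Its restriction to $B\Gamma$ differs from the given lift by a class in $H^i(\Gamma;\pi_iY)$. By \eqref{eq:good} again, after shrinking $N$ further we may modify the lift on $B(\Gamma/N)$ to make this difference vanish.
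\end{proof}

We apply this to free products $G\ast\bbZ$ with $G$ finite and to amalgamated products of two finite groups. Both are virtually free \cite[II.2.6]{Ser80}. A finite subgroup of $\Gamma$ meets the free group $N$ trivially, and so embeds in $\Gamma/N$.

\subsection{Killing homology}\label{ssec:killing}

Fix a torsion $j$-type $Y$ with a basepoint. For a space $P$ over $Y$, write $F(P)$ for the fiber of $P\to Y$.

\begin{defn}
A \emph{finite model} is a finite group $G$ with a map $BG\to Y$. An \emph{extension} of it is a finite model $G'$ with a map $BG\to BG'$ over $Y$ that is injective on fundamental groups.\tqed
\end{defn}

\begin{prop}\label{prop:kill}
Let $j\geq2$, and suppose that every torsion $(j-1)$-type receives an acyclic map from the classifying space of a locally finite group. If $G$ is a finite model and $z\in\widetilde H_q(F(BG);\bbZ)$, then $z$ maps to zero in $\widetilde H_q(F(BG');\bbZ)$ for some extension $G'$.
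\end{prop}
\begin{proof}
It suffices to construct a map $BG\to P$ over $Y$ for which $z$ dies in $F(P)$, where $P\simeq B\Gamma$ and $\Gamma$ is a finitely generated virtually free group containing $G$. Indeed, \cref{lem:factor} then supplies $G'=\Gamma/N$. As extensions compose, we may also write $z$ as a finite sum and kill one summand at a time.

First let $q=0$. We may suppose that $z$ is the difference of two points of $F(BG)$. These are points of $BG$ equipped with paths from their images to the basepoint of $Y$. Form $P$ by attaching an arc to $BG$ between the two points, and map the arc to $Y$ by the first path followed by the reverse of the second. Then $P\simeq B(G\ast\bbZ)$, and $z$ dies in $F(P)$.

Now let $q>0$. We may suppose that $z$ is supported on one component of $F(BG)$. This component has $\pi_i\cong\pi_{i+1}Y$ for $i\geq2$, and its fundamental group is an extension of a subgroup of $G$ by $\pi_2Y$. It is therefore a torsion $(j-1)$-type. Homology commutes with filtered unions of groups, so by hypothesis
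\[
z=h_\ast w\qquad\text{for some finite group $H$, map }h\colon BH\to F(BG),\text{ and }w\in H_q(H;\bbZ).
\]
The map $h$ consists of a map $\varphi\colon BH\to BG$ together with a homotopy from $BH\to BG\to Y$ to the constant map at the basepoint.

Choose $H\subset C$ as in \cref{lem:acyclic}, and write $\iota$ for the inclusion. The projection $F(BG)\times BC\to F(BG)$ is a homology isomorphism. So there is a finite subgroup $H\subset C_0\subset C$ for which
\begin{equation}\label{eq:czero}
(h,\iota)_\ast w=(h,\ast)_\ast w\in H_q(F(BG)\times BC_0)\qquad\text{and}\qquad\iota_\ast w=0\in H_q(BC_0).
\end{equation}
Form the pushout
\[
\begin{tikzcd}
BH\ar[r,"\iota"]\ar[d,"{(\varphi,\iota)}"']&BC_0\ar[d]\\
BG\times BC_0\ar[r]&P.
\end{tikzcd}
\]
Both maps out of $BH$ are injective on fundamental groups. Hence $P\simeq B\Gamma$ for the amalgamated product $\Gamma=(G\times C_0)\ast_HC_0$. Map $P$ to $Y$ using the projection to $BG$ on the lower left corner, the constant map on the upper right corner, and the homotopy provided by $h$.

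With this choice $F(BG\times BC_0)=F(BG)\times BC_0$, the constant map on the upper right corner has a canonical lift to $F(P)$, and the square
\[
\begin{tikzcd}
BH\ar[r,"\iota"]\ar[d,"{(h,\iota)}"']&BC_0\ar[d]\\
F(BG)\times BC_0\ar[r]&F(P)
\end{tikzcd}
\]
commutes up to homotopy. The image of $z$ in $H_q(F(P))$ is the image of $(h,\ast)_\ast w$, which vanishes by \eqref{eq:czero}.
\end{proof}

\begin{theorem}\label{thm:kt}
A connected $j$-truncated space $Y$ receives an acyclic map $BL\to Y$, with $L$ countable and locally finite, if and only if $Y$ is a torsion $j$-type.
\end{theorem}
\begin{proof}
Suppose such a map exists. Then $\pi_1Y$ is a quotient of $L$, and the universal cover of $Y$ has the homology of a subgroup of $L$. This homology is countable and torsion in positive degrees, so the same is true of the higher homotopy groups of $Y$.

For the converse we induct on $j$, taking $L=\pi_1Y$ when $j\leq1$. Let $j\geq2$. For any finite model $G$, the space $F(BG)$ has countably many components and countable homotopy groups, and hence countable homology. Starting from the trivial group, we can therefore apply \cref{prop:kill} along a diagonal enumeration. This produces a sequence of extensions
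\[
BG_0\to BG_1\to BG_2\to\cdots
\]
in which every reduced homology class of every $F(BG_i)$ eventually dies. The colimit is $BL$ for a countable locally finite group $L$, and comes with a map to $Y$. Its fiber $F(BL)\simeq\colim_iF(BG_i)$ is acyclic.
\end{proof}

\section{Mahowald invariants for arbitrary finite groups}\label{sec:universal}

We now apply \cref{thm:kt} to the sphere. The spaces $\Omega^\infty\tau_{\geq k}S$ are not truncated, but each is related to a truncated space by an acyclic map. We explain this in \cref{ssec:tower}, and deduce \cref{thm:A} in \cref{ssec:realize}.

\subsection{The Whitehead tower}\label{ssec:tower}

We use the Barratt--Priddy--Quillen theorem in the following form \cite{BP72,RW13}. There is an acyclic map $B\Sigma_\infty\to Q_0S^0$. If $X$ is a $G$-set of cardinality $N$, then the composite
\[
BG\to B\Sigma_N\to B\Sigma_\infty\to Q_0S^0
\]
represents the image of $X-N\in A(G)$ in $\pi^0(BG)$.

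For $k\geq1$ and a subgroup $\Theta\subset\pi_kS$, define
\[
S_\Theta=\operatorname{Fib}\left(\tau_{\geq k}S\to\Sigma^kH(\pi_kS/\Theta)\right).
\]
This spectrum is $(k-1)$-connected, and $\pi_kS_\Theta=\Theta$.

\begin{theorem}\label{thm:tower}
There is a tower $\cdots\to L_2\to L_1=\Sigma_\infty$ of countable locally finite groups with compatible acyclic maps $BL_k\to\Omega^\infty\tau_{\geq k}S$. For any $\Theta\subset\pi_kS$, there is also a countable locally finite group $L_\Theta$ over $L_k$ with a compatible acyclic map $BL_\Theta\to\Omega^\infty S_\Theta$.
\end{theorem}
\begin{proof}
Suppose $L_k$ has been constructed, and form the pullback
\[
\begin{tikzcd}
Y\ar[r]\ar[d]&\Omega^\infty S_\Theta\ar[d]\\
BL_k\ar[r]&\Omega^\infty\tau_{\geq k}S.
\end{tikzcd}
\]
The top map is acyclic, and so $Y$ is connected. On the other hand, $Y$ is the fiber of a map $BL_k\to K(\pi_kS/\Theta,k)$. As $\pi_kS$ is finite, $Y$ is a torsion $k$-type. By \cref{thm:kt} there is an acyclic map $BL_\Theta\to Y$, and composing with the top map proves the second claim. Taking $\Theta=0$ defines $L_{k+1}$.
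\end{proof}

The targets have abelian fundamental groups, so these acyclic maps are plus constructions. Together with the Hurewicz theorem, this proves \cref{thm:C}.

\subsection{Realizing the stable stems}\label{ssec:realize}

The homology classes in \cref{thm:A} will be stably spherical, which is what removes the indeterminacy.

\begin{theorem}\label{thm:universal}
Fix $k\geq1$ and a nonzero subgroup $\Theta\subset\pi_kS$. There exist a finite group $G$, a finite $G$-set $X$, and a homomorphism $s\colon\Theta\to\pi_k\Sigma^\infty BG$ such that $\overline X=X-|X|$ satisfies the following.
\begin{enumerate}
\item The map $\overline X\colon\Sigma^\infty_+BG\to S$ lifts to $S_\Theta$, and $\overline X\circ s(\theta)=\theta$ for all $\theta\in\Theta$.
\item We have $|M_G(\overline X)|=k$. If $z(\theta)\in H_k(G;\bbZ)$ is the Hurewicz image of $s(\theta)$, then $\langle y,z(\theta)\rangle=\theta$ for all $y\in M_G(\overline X)$.
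\end{enumerate}
If $\Theta$ is a $p$-group, then $G$ may be taken to be a $p$-group.
\end{theorem}
\begin{proof}
The acyclic map of \cref{thm:tower} induces an equivalence $\Sigma^\infty BL_\Theta\simeq\Sigma^\infty\Omega^\infty S_\Theta$. Stabilization therefore gives a homomorphism
\[
\Theta=\pi_k\Omega^\infty S_\Theta\to\pi_k\Sigma^\infty\Omega^\infty S_\Theta\cong\colim_{G\subset L_\Theta\text{ finite}}\pi_k\Sigma^\infty BG.
\]
Its composite with the counit $\Sigma^\infty\Omega^\infty S_\Theta\to S_\Theta$ is the identity of $\Theta$. As $\Theta$ is finitely presented, this homomorphism lifts to $s\colon\Theta\to\pi_k\Sigma^\infty BG$ for some finite $G\subset L_\Theta$. The composite $G\to L_\Theta\to\Sigma_\infty$ lands in some $\Sigma_N$, and so defines a finite $G$-set $X$. By construction $\overline X$ is the composite
\[
\Sigma^\infty_+BG\to\Sigma^\infty BL_\Theta\to S_\Theta\to S,
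\]
which proves (1).

If $\Theta$ is a $p$-group, let $P\subset G$ be a Sylow $p$-subgroup. The transfer splits $\Sigma^\infty BP\to\Sigma^\infty BG$ after localizing at $p$, so $s$ lifts to $\pi_k\Sigma^\infty BP$. Thus (1) continues to hold after restricting $X$ to $P$.

It remains to deduce (2) from (1). By (1) we have $\overline X\in m_k(G)$. Let $\widetilde X\colon\Sigma^\infty_+BG\to\tau_{\geq k}S$ be any lift of $\overline X$, with leading term $y$. Under the isomorphism $\pi_k\tau_{\geq k}S\cong\pi_kS$,
\[
\langle y,z(\theta)\rangle=\widetilde X\circ s(\theta)=\overline X\circ s(\theta)=\theta.
\]
As $\Theta\neq0$, no leading term is zero. Hence $\overline X\notin m_{k+1}(G)$.
\end{proof}

\begin{cor}\label{cor:universal}
\cref{cor:A} holds.
\end{cor}
\begin{proof}
(1) Let $\theta_1,\ldots,\theta_r$ be nonzero generators of $\pi_kS$. Choose $(G_i,X_i,s_i)$ as in \cref{thm:universal} for the subgroup generated by $\theta_i$. Set $G=\prod_iG_i$, and let $s\in\pi_k\Sigma^\infty BG$ be the sum of the images of the classes $s_i(\theta_i)$. Composition with $s$ defines a homomorphism $m_k(G)\to\pi_kS$ that vanishes on $m_{k+1}(G)$. The inflation of $\overline X_i$ to $G$ restricts to zero on the other factors, and so is sent to $\theta_i$.

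(2) Apply \cref{thm:universal} to the kernel $\Theta$ of $\pi_kS\to\pi_kR$. The map $S_\Theta\to R$ has $(k-1)$-connected source and is zero on $\pi_k$, so it lifts to $\tau_{\geq k+1}R$. Thus $\overline X$ vanishes in the $R$-cohomology of the $k$-skeleton of $BG$.
\end{proof}

\section{Elementary abelian groups}\label{sec:elem}

We now prove the results of \cref{ssec:introelem}. In \cref{ssec:level} we compute the image of $X_t$ in $BP$-cohomology. We use this to estimate its filtration in \cref{ssec:slope} and to find the Greek letter elements in \cref{ssec:greek}. The case of rank two is treated in \cref{ssec:ranktwo}.

Throughout, $p$ is odd and all spectra are $p$-local. Let $G=C_p^n\subset T=U(1)^n$, and let $\xi_1,\ldots,\xi_n$ be the standard characters of $T$. The $s$th power map $S^\chi\to S^{\chi^s}$ is a $p$-local equivalence of $G$-spectra under $S^0$ when $p\nmid s$, so the choice of $\lambda$ does not matter. We take $\lambda=\lambda_1+\cdots+\lambda_n$, where
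\[
\lambda_i=\bigoplus_{0\leq a_1,\ldots,a_{i-1}<p}\xi_i\xi_1^{a_1}\cdots\xi_{i-1}^{a_{i-1}},
\]
and abbreviate $m=(p-1)t-1$, so that $V_t=m\lambda$. By M\"obius inversion,
\[
X_1=\sum_{j=0}^n(-1)^jp^{(j-1)(j-2)/2}\sum_{[G:H]=p^j}[G/H],\qquad X_t=p^{t-1}X_1=X_1^t.
\]

We use the following consequence of the splitting of $G$-spectra away from $p$; compare \cite[\S2.1]{BHZ}. For $r\neq0$, the integral group $\pi_{r\lambda}S_G$ has rank one. The map $\Phi^G\colon\pi_{r\lambda}S_G\to\bbZ$, which we call the \emph{degree}, is injective modulo torsion, and its image is generated by a power of $p$. If $r>0$ and $y\in\pi_{r\lambda}S_G$ has degree $p^t$, then comparing marks shows $a_{r\lambda}y=X_t$.

\subsection{Level structures}\label{ssec:level}

Let $\Gamma$ be the cosimplicial ring $\pi_\ast BP^{\wedge(\bullet+1)}$, and let $I_i=(v_0,\ldots,v_{i-1})$ with $v_0=p$. The cohomology of $\Gamma/I_i$ is $\operatorname{Ext}_{BP_\ast BP}(BP_\ast,BP_\ast/I_i)$. By definition, $\alpha_t^{(n)}$ is the image of $v_n^t$ under the connecting homomorphisms of the sequences
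\begin{equation}\label{eq:greekses}
0\to\Gamma/I_{i-1}\xrightarrow{v_{i-1}}\Gamma/I_{i-1}\to\Gamma/I_i\to0\qquad(1\leq i\leq n).
\end{equation}
Here and below we omit shifts of the internal grading.

Set $B_i=B(C_p^i\times U(1)^{n-i})$. For a complex $T$-representation $W$, write $R_i(W)$ for the cosimplicial group $(BP^{\wedge(\bullet+1)})^\ast(B_i^W)$, and $R_i=R_i(0)$. Using the orientation of the first smash factor, $R_0$ is levelwise the graded power series ring $\Gamma[[x_1,\ldots,x_n]]$, and $R_i(W)$ is levelwise free of rank one over $R_i$. The zero section of $W'$ induces a cosimplicial map $e(W')\colon R_i(W+W')\to R_i(W)$, given by multiplication with the Euler class.

The ring $BP^\ast B_i$ is even and torsion-free \cite{Lan70,RWY98}. As $B_i$ is the circle bundle of $\xi_i^p$ over $B_{i-1}$, there are cofiber sequences
\begin{equation}\label{eq:gysin}
B_i^W\to B_{i-1}^W\to B_{i-1}^{W+\xi_i^p},
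\end{equation}
and by evenness these induce short exact sequences
\begin{equation}\label{eq:rses}
0\to R_{i-1}(W+\xi_i^p)\xrightarrow{e(\xi_i^p)}R_{i-1}(W)\to R_i(W)\to0.
\end{equation}

The following is a version of Drinfeld's construction of level structures \cite{Dri74}. Closely related elements of equivariant Lazard rings appear in \cite{HM}. We write $\lambda_{\leq i}=\lambda_1+\cdots+\lambda_i$.

\begin{lemma}\label{lem:level}
There are cosimplicial quotient rings $R_0=D_0\to D_1\to\cdots\to D_n$ with the following properties, where $D_i(W)=D_i\otimes_{R_0}R_0(W)$.
\begin{enumerate}
\item Levelwise, $D_i$ is a quotient of $R_i$. It is complete for the $(x_1,\ldots,x_n)$-adic filtration, with associated graded $(\Gamma/I_i)[x_1,\ldots,x_n]$. In particular it is a domain.
\item There are exact sequences
\[
0\to D_{i-1}(W+\xi_i^p)\xrightarrow{f_i}D_{i-1}(W+\lambda_i)\to D_i(W+\lambda_i)\to0,
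\]
where $e(\lambda_i)f_i=e(\xi_i^p)$ and $f_i$ has constant term $v_{i-1}$.
\item Multiplication by $e(\lambda_{\leq i})$ defines a map $D_i(W+\lambda_{\leq i})\to R_i(W)$.
\item There is a $0$-cocycle $w\in D_n((p-1)\lambda)$ with constant term $\pm v_n$ for which $e(\lambda)^{p-1}w=p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $D_{i-1}$ has been constructed, where $1\leq i\leq n+1$, and work in a fixed cosimplicial degree. Write $F$ for the formal group law. The $p^{i-1}$ elements
\[
x_a=[a_1](x_1)+_F\cdots+_F[a_{i-1}](x_{i-1})\qquad(0\leq a_j<p)
\]
of $D_{i-1}$ are roots of the $p$-series, are closed under formal negation, and have distinct linear terms. As $D_{i-1}$ is a complete domain, repeated division gives
\begin{equation}\label{eq:pseries}
[p](U)=g(U)\prod_a(U+_Fx_a)\qquad\text{in }D_{i-1}[[U]].
\end{equation}
Setting all $x_j$ to zero shows that $g(0)$ has constant term $v_{i-1}\in\Gamma/I_{i-1}$.

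For $i\leq n$, set $f_i=g(x_i)$, so that $e(\lambda_i)f_i=e(\xi_i^p)$. The element $e(\lambda_i)$ is nonzero in the domain $D_{i-1}$. Hence $f_i$ is determined by this equation, and defines a cosimplicial map. Set $D_i=D_{i-1}/(f_i)$. The initial form $v_{i-1}$ of $f_i$ is a nonzero element of the associated graded domain, which gives (1) and (2). By induction we have $e(\lambda_{\leq i})f_i=e(\lambda_{\leq i-1})e(\xi_i^p)$ in $R_{i-1}$. This vanishes in $R_i$, proving (3).

For $i=n+1$, the linear term of \eqref{eq:pseries} reads $p=g(0)\prod_{a\neq0}x_a$. The product is $e(\lambda)^{p-1}$ times a unit, whose constant term is a power of $(p-1)!\equiv-1\pmod p$. This defines $w$, and $w$ is a cocycle because multiplication by $e(\lambda)$ is injective on $D_n$.
\end{proof}

Write $R=BP^\ast BG$ and $b=e(\lambda)\in R$. By \cref{lem:level}(3), the products $b^rw^t\in R$ are well defined for $r\geq1$.

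\begin{prop}\label{prop:bp}
The image of $X_t$ in $R$ is $b^{(p-1)t}w^t$. If $y\in\pi_{V_t}S_G$ has degree $p^t$, then its image in $BP^\ast(BG^{V_t})\cong R$ is $bw^t$.
\end{prop}
\begin{proof}
Let $\mathfrak a\subset R$ be the ideal of elements with a nonzero integer multiple in $bR$. As $\pi_{(r+1)\lambda}S_G$ contains a class of nonzero degree, the images of $X_1$ and $y$ lie in $\mathfrak a$. So does $\pi=b^{p-1}w$.

\cref{lem:level} gives $(\pi-p)b=0$. The class $(X_1-p)a_\lambda$ has degree zero and so is torsion, giving $(X_1-p)b=0$. As $R$ is torsion-free, both $\pi$ and $X_1$ act on $\mathfrak a$ as multiplication by $p$. Thus $p\pi=X_1\pi=pX_1$, so that $X_1=\pi$ and $X_t=\pi^t$.

It follows that $b^my=X_t=b^m\cdot bw^t$. Multiplying by $bw^t$ gives
\[
0=\pi^t(y-bw^t)=p^t(y-bw^t),
\]
and so $y=bw^t$.
\end{proof}

\subsection{The Mahowald filtration}\label{ssec:slope}

Write $H^\ast(G;\bbF_p)=\Lambda[u_1,\ldots,u_n]\otimes\bbF_p[x_1,\ldots,x_n]$, and let $\bar e$ be the mod $p$ Euler class of $\lambda$. Up to sign, $\bar e$ is the Moore determinant $\det(x_i^{p^{j-1}})$. For $r\geq0$, consider the product of lens spaces
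\[
Z_r=\prod_{i=1}^nS\left((rp^{i-1}+1)\xi_i\right)/C_p\to BG.
\]
This is a closed stably complex manifold of dimension $2r\dim_{\mathbb C}\lambda+n$. The lexicographically leading monomial of $\bar e$ is $\prod_ix_i^{p^{i-1}}$, and so
\begin{equation}\label{eq:lens}
\langle\bar e^{\,r}u_1\cdots u_n,[Z_r]\rangle=\pm1.
\end{equation}

We also need the following case of the equivariant periodicity theorem.

\begin{theorem}[{\cite[Theorems 1.3 and 1.10, Example 1.11]{BHLM}}]\label{thm:bhlm}
There exist compact $G$-spectra $Y$ for which $\Phi^HY$ has type $\operatorname{rk}(G/H)$ for every $H\subset G$. Any such $Y$ admits, for some $k\geq1$, a self map $f\colon S^{k\bar\rho}\wedge Y\to Y$ for which $\Phi^Gf$ acts on rational homology as $p^k$ times a $p$-local unit. Here $\bar\rho$ is the reduced complex regular representation.\qed
\end{theorem}

Power maps give an equivalence $S^{(p-1)\lambda}\simeq S^{\bar\rho}$ under $S^0$, so we may replace $\bar\rho$ by $(p-1)\lambda$.

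\begin{theorem}\label{thm:slope}
There is a constant $c$ for which, for all $t\geq 1$,
\[
2(p^n-1)t-c\leq|M_G(X_t)|\leq2(p^n-1)t+n.
\]
\end{theorem}
\begin{proof}
For the upper bound, set $r=(p-1)t$, so that $\dim Z_r=2(p^n-1)t+n$. It suffices to show that $X_t$ is nonzero in $BP^0Z_r$. Consider the image of $X_t\cap[Z_r]$ in $\widetilde{BP}_\ast(BC_p^{\wedge n})$. These groups vanish below degree $n$, and in degree $n$ are generated by the toral class $\gamma$. By the Conner--Floyd conjecture, proved by Ravenel and Wilson \cite{RW80}, the annihilator of $\gamma$ is $I_n$.

By \cref{prop:bp}, $X_t$ is a power series in $x_1,\ldots,x_n$ whose terms of lowest order are $\pm v_n^t\bar e^{\,r}$ modulo $I_n$. Monomials of higher order cap with $[Z_r]$ into degrees below $n$, and so contribute nothing. By \eqref{eq:lens}, the image of $X_t\cap[Z_r]$ is $\pm v_n^t\gamma\neq0$.

For the lower bound, take $Y$ and $f$ as in \cref{thm:bhlm}. After suspending $Y$, there are maps $S\to\Phi^GY\to S$ whose composite is nonzero. As $\Phi^G$ is given by inverting $a_\lambda$, these lift to maps $i\colon S^{-N\lambda}\to Y$ and $q\colon Y\to S^{N\lambda}$ for some $N$. The composite $qf^si$ lies in $\pi_{r\lambda}S_G$ for $r=sk(p-1)-2N$. Its degree has $p$-adic valuation $sk+c'$, with $c'$ independent of $s$. For large $s$ it follows that $X_{sk+c'}$ is divisible by $a_{r\lambda}$, and so factors through $BG^{r\lambda}$. The bottom cell of this spectrum has dimension $2(p^n-1)sk-4N\dim_{\mathbb C}\lambda$. As $X_{t+1}=pX_t$, the lower bound follows for all $t$.
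\end{proof}

\subsection{Greek letter elements}\label{ssec:greek}

Set $W_i=V_t+\xi_{i+1}^p+\cdots+\xi_n^p$ and $Y_i=B_i^{W_i}$, so that $Y_n=BG^{V_t}$. The sequences \eqref{eq:gysin} have connecting maps $\Sigma^{-1}Y_{i-1}\to Y_i$. The bottom cell of $Y_0$ has dimension $d+n$, and we obtain a class
\[
\iota\colon S^d\to\Sigma^{-n}Y_0\to Y_n=BG^{V_t}.
\]
The connecting maps are transfers for circle bundles. So under the Thom isomorphism, the Hurewicz image $h(\iota)$ is the fundamental class of the fiber $T/G$ of $BG\to BT$. It pairs with $u_1\cdots u_n$ to $\pm1$.

We use the same letter for a class $y\in\pi_{V_t}S_G$ and for the induced map $BG^{V_t}\to S$.

\begin{prop}\label{prop:greek}
If $y\in\pi_{V_t}S_G$ has degree $p^t$, then $y\circ\iota\in\pi_dS$ is represented in the Adams--Novikov spectral sequence by $\pm\alpha_t^{(n)}$.
\end{prop}
\begin{proof}
Let $S_{s+1}\to S_s\to K_s=BP\wedge S_s$ be the canonical Adams--Novikov tower of the sphere. The complex $[Y_i,\Sigma^\bullet K_\bullet]_\ast$ is the normalization of $R_i(W_i)$. We argue as in the geometric boundary theorem \cite{JMWZ75}.

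Suppose that, up to suspension, a map $Y_i\to S_s$ represents a class $z\in H^s(R_i(W_i))$. By \eqref{eq:rses}, the composite $Y_i\to K_s$ extends over $B_{i-1}^{W_i}$. We obtain a map of cofiber sequences
\[
\begin{tikzcd}
Y_i\ar[r]\ar[d]&B_{i-1}^{W_i}\ar[r]\ar[d]&Y_{i-1}\ar[d]\\
S_s\ar[r]&K_s\ar[r]&\Sigma S_{s+1}.
\end{tikzcd}
\]
The right vertical map lifts the composite $\Sigma^{-1}Y_{i-1}\to Y_i\to S_s$. It represents $\pm\delta_iz$, where $\delta_i$ is the connecting homomorphism of \eqref{eq:rses}. Iterating, $y\circ\iota$ is represented by the restriction of $\pm\delta_1\cdots\delta_n(y)$ to the bottom cell of $Y_0$.

By \cref{lem:level}, there are maps of short exact sequences
\[
\begin{tikzcd}[column sep=small]
D_{i-1}(W_{i-1}+\lambda_{\leq i-1})\ar[r,"f_i"]\ar[d,"e(\lambda_{\leq i-1})"]&D_{i-1}(W_i+\lambda_{\leq i})\ar[r]\ar[d,"e(\lambda_{\leq i})"]&D_i(W_i+\lambda_{\leq i})\ar[d,"e(\lambda_{\leq i})"]\\
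R_{i-1}(W_{i-1})\ar[r,"e(\xi_i^p)"]&R_{i-1}(W_i)\ar[r]&R_i(W_i).
\end{tikzcd}
\]
For $i=n$, the right vertical map sends $w^t$ to the class of $y$, by \cref{prop:bp}. For $i=1$, the left vertical map is the identity. We may therefore compute $\delta_1\cdots\delta_n(y)$ by applying the connecting homomorphisms of the top rows to $w^t$. Passing to constant terms maps the top rows to the sequences \eqref{eq:greekses}, and sends $w^t$ to $\pm v_n^t$. On $D_0(W_0)=R_0(W_0)$ it is restriction to the bottom cell. The proposition follows.
\end{proof}

\begin{theorem}\label{thm:greek}
Suppose $\pi_{V_t}S_G$ contains a class of degree $p^t$. Then $\alpha_t^{(n)}$ is a permanent cycle, $X_t\in m_d(G)$, and $X_t$ has a leading term whose value on $[Z_m]$ is represented by $\pm\alpha_t^{(n)}$.
\end{theorem}
\begin{proof}
Let $y$ be such a class. The first claim follows from \cref{prop:greek}. For the rest we average $y$ over the diagonal group $\Delta=(\bbF_p^\times)^n\subset\operatorname{Aut}(G)$.

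For $g\in\Delta$, the summands of $g^\ast\lambda$ are powers of the summands of $\lambda$. So power maps give a map $S^{V_t}\to S^{g^\ast V_t}$ under $S^0$, and hence a self map
\[
\sigma_g\colon BG^{V_t}\to BG^{g^\ast V_t}\to BG^{V_t}.
\]
This satisfies $\sigma_g\circ\zeta=\zeta\circ Bg$, where $\zeta\colon\Sigma^\infty_+BG\to BG^{V_t}$ is the zero section. The composite $y\sigma_g$ is again induced by a class of degree $p^t$. Thus if $\epsilon=|\Delta|^{-1}\sum_g\sigma_g$, then $y\epsilon^N$ is induced by a class of degree $p^t$ for every $N$, and $y\epsilon^N\zeta=X_t$.

The map $\zeta^\ast$ identifies $H^\ast(BG^{V_t};\bbF_p)$ with the ideal $\bar e^{\,m}H^\ast(G;\bbF_p)$, and identifies $\epsilon^\ast$ with the projection onto the $\Delta$-invariants. We have $g^\ast\bar e=\det(g)\bar e$ and $m\equiv-1\pmod{p-1}$. So the invariants vanish below degree $d$, and in degree $d$ are spanned by $\bar e^{\,m}u_1\cdots u_n$.

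It follows that $\epsilon$ acts nilpotently on $H^j(BG^{V_t};\pi_jS)$ for $j<d$, and hence on $[BG^{V_t},\tau_{<d}S]$. So $y\epsilon^N$ lifts to $\tau_{\geq d}S$ for large $N$, proving $X_t\in m_d(G)$. Let $c\in H^d(BG^{V_t};\pi_dS)$ be the class determined by such a lift. Then $\zeta^\ast\epsilon^\ast c$ is a leading term of $X_t$.

The group $H_d(BG^{V_t};\bbZ)\cong H_n(G;\bbZ)$ is killed by $p$, and so embeds in mod $p$ homology. On mod $p$ homology in this degree, $\epsilon_\ast$ has rank one and is determined by pairing with $\bar e^{\,m}u_1\cdots u_n$. By \eqref{eq:lens} we find $\epsilon_\ast\zeta_\ast[Z_m]=\pm\epsilon_\ast h(\iota)$. Therefore
\[
\langle\zeta^\ast\epsilon^\ast c,[Z_m]\rangle=\pm\langle c,\epsilon_\ast h(\iota)\rangle=\pm y\epsilon^{N+1}\circ\iota,
\]
which is represented by $\pm\alpha_t^{(n)}$ by \cref{prop:greek}.
\end{proof}

\subsection{Rank two}\label{ssec:ranktwo}

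Now let $n=2$. In this subsection $L_1$ denotes localization at $p$-local $K$-theory. Write $\mathcal I$ for the thick ideal of compact $G$-spectra $Y$ for which $\Phi^HY$ has type at least $\operatorname{rk}(G/H)$ for all $H\subset G$.

\begin{lemma}\label{lem:euler}
The Euler class $a_\lambda\colon S^0\to S^\lambda$ factors through an object of $\mathcal I$.
\end{lemma}
\begin{proof}
Let $S_G\to E$ be the finite localization away from $\mathcal I$. Its fiber is a filtered colimit of objects of $\mathcal I$, so it suffices to prove that $a_\lambda$ vanishes in $\pi_0^G(S^\lambda\wedge E)$.

Geometric fixed points preserve finite localizations. Thus $\Phi^GE=0$, and $\Phi^HE=H\bbQ$ for $|H|=p$. The underlying spectrum of $E$ is $L_1^fS\simeq L_1S$ \cite{Mil81}, with trivial action. Each subgroup of order $p$ fixes a subspace of $\lambda$ of real dimension $2$, so the homotopy groups of $(\widetilde EG\wedge S^\lambda\wedge E)^G$ are concentrated in degree $2$. Hence
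\[
\pi_0^G(S^\lambda\wedge E)\cong\pi_0L_1BG^\lambda.
\]
Let $\overline B$ be the quotient of $BG^\lambda$ by its bottom cell $S^{2p+2}$. As $\pi_{-2p-2}L_1S=0$, this group embeds in $\pi_0L_1\overline B$.

Fix a positive integer $s$ that is a primitive root mod $p^2$. The $s$th power automorphism of $G$ preserves $\mathcal I$. Together with the $s$th power map $S^\lambda\to S^{\psi^s\lambda}$, it induces compatible self maps $\sigma$ of $(S^\lambda\wedge E)^G$, of $BG^\lambda$, and of $\overline B$. The class $a_\lambda$ is fixed by $\sigma$. It therefore suffices to show that $\sigma$ acts on $\pi_0L_1\overline B$ as multiplication by $s$, since $s-1$ is a unit.

The spectrum $\overline B$ is rationally trivial, so $L_1\overline B$ is the fiber of $\psi^s-1$ on $KU\wedge\overline B$ \cite{Bou79}, and $KU_j\overline B$ is Pontryagin dual to $KU^{j+1}\overline B$. We have $KU^1\overline B=0$ and $KU^0\overline B\subset KU^0BG^\lambda$. It follows that $\pi_0L_1\overline B$ is Pontryagin dual to
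\[
\operatorname{Ker}(\psi^s-1\colon KU^2\overline B\to KU^2\overline B)\cong\{x\in KU^0\overline B:\psi^sx=sx\}.
\]
Finally, $\sigma^\ast=\psi^s$ on $KU^0BG^\lambda$. Indeed, both are semilinear over the action of $\psi^s$ on $KU^0BG$, and both multiply the Thom class by $\prod_{\chi\subset\lambda}(1+\chi+\cdots+\chi^{s-1})$; compare \cite[\S3.2]{BHZ}.
\end{proof}

\begin{theorem}\label{thm:ranktwo}
There is an integer $k\geq1$ for which $\pi_{V_t}S_G$ contains a class of degree $p^t$ whenever $k\mid t$. For any $t$ for which such a class exists, $|M_G(X_t)|=d$ and $M_G(X_t)$ has a value detected by $\beta_t$.
\end{theorem}
\begin{proof}
Factor $a_\lambda$ as $S^0\xrightarrow{i}Y\xrightarrow{q}S^\lambda$ with $Y\in\mathcal I$. After adding a wedge summand, we may suppose that $\Phi^HY$ has type exactly $\operatorname{rk}(G/H)$ for all $H$. Let $f$ and $k$ be as in \cref{thm:bhlm}. For $t=sk$, the composite
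\[
qf^si\colon S^{(p-1)t\lambda}\to S^\lambda
\]
is a class in $\pi_{V_t}S_G$ whose degree is $p^t$ times a unit. This proves the first claim.

For the second, let $\theta\in\pi_dS$ be the value provided by \cref{thm:greek}. The class $\beta_t$ is nonzero on the $E_2$-page \cite{MRW77}, and no differential can hit the $2$-line. So $\theta$ has Adams--Novikov filtration exactly $2$. The restriction of $X_t$ to the $d$-manifold $Z=Z_m$ is $\theta\circ c$, where $c\colon Z\to S^d$ collapses onto the top cell. It suffices to prove that $\theta\circ c\neq0$, as then $X_t\notin m_{d+1}(G)$.

Let $C$ be the fiber of $S\to L_1S$. As $d$ is even and positive, $\pi_dL_1S=0$, and $\theta$ lifts to $\tilde\theta\in\pi_dC$. The map $C\to S$ factors through the fiber of $S\to H\bbQ$, and both factors are zero in $BP$-homology. It therefore raises Adams--Novikov filtration by at least $2$ \cite{JMWZ75}. Hence $\tilde\theta$ has nonzero Hurewicz image in $BP_dC$.

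As $Z$ is stably complex, $c^\ast\colon BP_dC\to(BP\wedge C)^0Z$ is split injective. Thus $\tilde\theta\circ c\neq0$ in $[\Sigma^\infty Z,C]$. By the space-level splitting of the image of $J$, recalled in \cite[\S2.2]{BHZ}, the map $[\Sigma^\infty\Sigma Z,S]\to[\Sigma^\infty\Sigma Z,L_1S]$ is surjective. So $[\Sigma^\infty Z,C]\to[\Sigma^\infty Z,S]$ is injective, and $\theta\circ c\neq0$.
\end{proof}

\end{document}
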